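# Discrete Distributional Double Forms and the BGG Complexes in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hessian, elasticity and div div complexes, and their analogues in $\mathbb R^n$, are discretized on arbitrary triangulations by piecewise polynomial measures that satisfy the balancing condition of tropical geometry. We prove that the discrete complexes have the correct cohomology, also under partial boundary conditions. For natural boundary conditions we obtain local $L^2$-bounded commuting projections, uniform Poincaré inequalities, and convergent methods of arbitrary order for all associated Hodge Laplace problems. We also answer a question of Hu and Lin for their canonical degrees of freedom of lowest order. These form a complex with the correct cohomology in every dimension, whose second-order operator is a matrix of toric intersection numbers.

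## 1. Introduction

Distributional finite element complexes go back to Braess and Schöberl [5]. For the de Rham complex their theory is available in every dimension: Licht [19] determined the homology, and Christiansen and Licht [10] proved Poincaré–Friedrichs inequalities. Plates, elasticity and linearized gravity lead instead to the Bernstein–Gelfand–Gelfand (BGG) complexes of double forms [3]. Distributional spaces matter more there, because conformity is expensive. The $C^1$ elements of [16], for instance, have degree at least $2^n+1$.

Distributional BGG complexes have been found one at a time, in dimensions two and three. They include the Regge complex [8, 9], its higher order versions [11], and Hessian and div div complexes [18]. A polygonal Hessian complex in the plane is analyzed in [12]. Finite element spaces of double forms in any dimension were constructed by Berchenko-Kogan and Gawlik [4] and by Hu and Lin [17]. The latter authors leave open whether their spaces form complexes and whether the cohomology is correct, and they give a dimension count as evidence. One obstacle is that the pattern calls for Dirac measures in codimension three and higher, which two derivatives of a piecewise polynomial never produce.

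An example shows how we proceed. Let $u$ be a Lagrange finite element function in three dimensions. Its distributional Hessian is
$$\nabla^2u=\nabla^2_{\mathcal T}u+\sum_Fq_F\,\nu_F\otimes\nu_F\;\mathrm ds_F ,$$
where $q_F$ is the jump of the normal derivative across the face $F$. The piecewise Hessian $\nabla_{\mathcal T}^2u$ has continuous tangential-tangential traces. The jumps satisfy $\sum_{F\supset e}q_F\nu_F=0$ on each interior edge $e$, if the normals are oriented cyclically around $e$. These two constraints are the same *balancing condition*, in codimensions zero and one. We impose it in every codimension.

This gives the following results, for every dimension $n$ and each of the $n$ BGG complexes of double forms.

1. For every degree $s\ge n+1$, the balanced forms constitute a subcomplex of the distributional BGG complex with the correct cohomology (Theorem 4.3).
2. There is a local, $L^2$-bounded commuting projection onto this subcomplex, and Poincaré inequalities hold uniformly in the mesh (Theorem 5.2). The Hodge Laplace problems at all indices have stable and convergent discretizations (Theorem 5.4).
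3. The lowest order trace moments and Dirac measures of [17] form a complex with the correct cohomology, a commuting interpolant and uniform Poincaré inequalities (Theorem 6.4). The missing operator is given by an explicit formula.

Several ideas come from elsewhere. Balanced polyhedral currents are the $\delta$-forms of Gubler and Künnemann [15], in the generality of Mihatsch [20]. Lemma 4.1 is a version of the known vanishing theorem for Ishida's complex [21] and the skeletal rigidity complexes [22], and we prove it in the manner of [1]. Formula (6.1) is Brion's localization formula [6] for Minkowski weights [13]. Our filtration is modelled on intersection homology [14], our retractions on the regularizers of [19], and our gluing argument on Weil's [23].

Section 2 fixes notation. Section 3 defines the spaces, and Section 4 computes their cohomology. Section 5 contains the projections and the convergence theory. Section 6 treats the complexes of lowest order.

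## 2. Preliminaries

### 2.1. Triangulations and currents

Let $\Omega\subset\mathbb R^n$ be a bounded polyhedral domain whose boundary is locally a Lipschitz graph. Let $\mathcal T$ be a triangulation with hat functions $\lambda_v$. We identify simplices with their vertex sets and write $c(F)=n-\dim F$. As in [19], subcomplexes $\mathcal U$ and $\mathcal V$ triangulate complementary closed parts $\Gamma_N$ and $\Gamma_T$ of $\partial\Omega$. Currents are supported in $\overline\Omega$ and act on test forms vanishing near $\Gamma_N$.

An oriented simplex $F\notin\mathcal U$ defines a current $[F]$ of degree $c(F)$ by $\int\varphi\wedge[F]=\int_F\varphi$. If the vertex list of $F$ is that of $G$ followed by $y$, we write $F=(G,y)$. Then $[G]$ has coefficient $+1$ in $d[F]$.

For $\sigma\in\mathcal T$ or $\sigma=\emptyset$, let $C(\sigma)$ be the complex spanned by the $[F]$ with $\sigma\subseteq F\notin\mathcal U$, where $d$ discards faces not containing $\sigma$. The complex $C=C(\emptyset)$ has cohomology $\mathcal H^k(C)=\mathcal H_{n-k}(\mathcal T,\mathcal U)$. We assume the *local patch condition*, and the same with $\mathcal U$ and $\mathcal V$ exchanged:

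**(P)** For $\sigma\neq\emptyset$, the complex $C(\sigma)$ is exact in positive degrees. The space $\mathcal H^0(C(\sigma))$ vanishes if $\sigma\in\mathcal V$. Otherwise it is spanned by the sum of the positively oriented $n$-simplices containing $\sigma$.

This holds if $\Gamma_T=\emptyset$, if $\Gamma_N=\emptyset$, and if both are piecewise linear $(n-1)$-manifolds with a common boundary [19, Section 4].

Let $\mathcal P_t\Lambda^a(F)$ be the space of $a$-forms on $F$ with polynomial coefficients of degree at most $t$. The maximal distributional de Rham complex of [19] is
$$Z_s^k=\bigoplus_{F\notin\mathcal U}\mathcal P_{s-a}\Lambda^a(F)\wedge[F],\qquad a=k-c(F).$$
Its differential has a horizontal and a vertical part:
$$d(\omega\wedge[F])=d\omega\wedge[F]+(-1)^a\omega\wedge d[F].\tag{2.1}$$

### 2.2. The BGG complexes

Let $\mathrm{Alt}^b$ be the space of constant $b$-forms. A *double form* of type $(k,b)$ takes values in $\mathrm{Alt}^k\otimes\mathrm{Alt}^b$, and $d$ acts on the first factor. Put
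$$S(\alpha\otimes\beta)=\sum_i dx_i\wedge\alpha\otimes\iota_{e_i}\beta,\qquad \kappa(\alpha\otimes\beta)=\alpha\otimes\iota_x\beta .$$
Then $dS=-Sd$ and $d\kappa-\kappa d=S$. Fix $0\le\ell\le n-1$. On type $(k,\ell+1)$, the map $S$ is injective for $k\le\ell$ and surjective for $k\ge\ell$ [3].

Let $\mathbb B^k$ be $(\operatorname{ran}S)^\perp$ in type $(k,\ell)$ if $k\le\ell$, and $\ker S$ in type $(k,\ell+1)$ if $k>\ell$. Let $P$ be the orthogonal projection onto $\mathbb B^k$. The *BGG complex* consists of the $\mathbb B^k$-valued fields, $0\le k\le n$, with
$$D=Pd\quad(k<\ell),\qquad D=dS^{-1}d\quad(k=\ell),\qquad D=d\quad(k>\ell).$$
For $n=3$, the values $\ell=0,1,2$ give the Hessian, elasticity and div div complexes.

The *twisted complex* consists of pairs $(u,w)$ of types $(k,\ell)$ and $(k,\ell+1)$, with $d_S(u,w)=(du-Sw,dw)$. With the pseudoinverse $S^+$, define
$$\begin{aligned}Ju&=(u,S^+du),&Q(u,w)&=Pu&&(k\le\ell),\\ Jw&=(0,w),&Q(u,w)&=P(w+dS^+u)&&(k>\ell).\end{aligned}$$
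These are cochain maps between the two complexes, and
$$QJ=\mathrm{Id},\qquad \mathrm{Id}-JQ=d_SB+Bd_S,\qquad B(u,w)=(0,-S^+u).\tag{2.2}$$
This is the usual BGG reduction [3, 7], and it follows by substitution from $dS=-Sd$. It applies to any spaces of currents preserved by $d$, $S$ and $S^*$, since $S^+$ and $P$ are polynomials in $S$ and $S^*$.

Let $W$ be the space of affine functions on $\mathbb R^n$, and let $\mathbb V=\Lambda^{\ell+1}W$. On $\Lambda W$, we write $\iota_y$ for contraction with evaluation at the point $y$, and $\alpha\mapsto\bar\alpha\in\mathrm{Alt}$ for the map induced by differentiation. Identifying $\mathrm{Alt}^1$ with the linear functions, we set
$$\Psi(u,w)=1\wedge(u-\kappa w)+w,\qquad\Psi^{-1}\alpha=(\overline{\iota_x\alpha},\bar\alpha).$$
Then $d\Psi=\Psi d_S$. So $\Psi$ identifies the twisted complex with the $\mathbb V$-valued de Rham complex, and it does not depend on the origin.

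### 2.3. Local operators

We consider a shape-regular family of triangulations, which need not be quasi-uniform. Constants may depend on $\Omega$, on $s$ and on the shape regularity. Let $h_F$ be the diameter of some $n$-simplex containing $F$. A sum $\omega$ of surface measures with densities $\omega_F$ has the norm
$$\|\omega\|_h^2=\sum_Fh_F^{-c(F)}\|\omega_F\|_{L^2(F)}^2,$$
which scales like the $L^2$ norm.

A *patch* consists of a bounded number of layers of simplices around an $n$-simplex $T$. To *normalize* is to pull everything back by $x\mapsto x_T+h_Tx$, where $x_T\in T$. This includes $W$ and both factors of a double form.

A linear map is *local* if its value on a patch depends only on its argument on a larger patch, with a uniform bound after normalization. We use $\|\cdot\|_h$ on discrete spaces, $H^{-N}$ norms on distributions, and $C^N$ norms on smooth forms. The bound is required for every $N$ when distributions are arguments or smooth forms are values, and for some $N$ in the opposite cases.

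Compositions of local maps are local, and so are $d,S,J,Q$ and $\Psi^{\pm1}$. In the norms $L^2$ and $\|\cdot\|_h$, a local map from type $(a,b)$ to type $(a',b')$ carries the factor $h_T^{a+b-a'-b'}$.

A *local retraction* is a local cochain projection $\mathsf R$ onto a subcomplex such that $\mathrm{Id}-\mathsf R=dK+Kd$ with $K$ local.

**Lemma 2.1.** *Let $\Phi^0\subseteq\dots\subseteq\Phi^N=Z$ be graded subspaces of a complex. Let $H$ have degree $-1$, with $H\Phi^0=0$. Suppose that $R=\mathrm{Id}-dH-Hd$ maps $\Phi^j$ into $\Phi^{\max(j-1,0)}$. Then $R^N$ is a cochain projection onto $\{\omega\in\Phi^0\mid d\omega\in\Phi^0\}$. It is a local retraction if $d$ and $H$ are local.*

*Proof.* Both $R^N\omega$ and $dR^N\omega=R^Nd\omega$ lie in $\Phi^0$. On the stated subcomplex, $R=\mathrm{Id}$. The homotopy is $K=H(\mathrm{Id}+R+\dots+R^{N-1})$. ∎

**Lemma 2.2.** *There is a local retraction of $Z_s$ onto $C$ whose homotopy preserves every $Z_t$ with $t\le s$.*

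*Proof.* Let $\Phi^j$ be the sum of $C$ and the forms on simplices of dimension at most $j$. On each $F$, let $H$ be the Poincaré operator centred at the barycentre. By (2.1), $R$ sends a form on $F$ to a multiple of $[F]$ plus forms on the facets of $F$. Apply Lemma 2.1. ∎

**Lemma 2.3.** *Let a finite-dimensional complex be attached to the star of each simplex. Suppose that, for each combinatorial type of star, it depends continuously on the vertex positions and has cohomology of constant dimension, as long as the $n$-simplices remain positively oriented. Then the pseudoinverses of its differentials are uniformly bounded after normalization.*

*Proof.* There are finitely many combinatorial types. The normalized positions lie in a compact set of positively oriented configurations. The ranks are constant, so the pseudoinverses are continuous on that set. ∎

We apply this to the complexes of Lemmas 4.1 and 6.3. The proofs of those lemmas use only the orientation and the combinatorial condition (P).

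## 3. Discrete distributional double forms

The spaces $Z_s^{k,b}=Z_s^k\otimes\mathrm{Alt}^b$ are preserved by $d$ and $S$, but not by $S^*$. We therefore pass to subspaces.

Let $N_F\subseteq\mathrm{Alt}^1$ be the conormal space of $F$. Let $\mathrm{Fil}_F^i=\mathrm{Alt}^{b-i}\wedge\Lambda^iN_F$ be the space of $b$-forms with at least $i$ conormal factors, with $\mathrm{Fil}^i_F=\mathrm{Alt}^b$ for $i\le0$. Then
$$\mathrm{Fil}_F^i/\mathrm{Fil}_F^{i+1}\simeq\mathrm{Alt}^{b-i}(F)\otimes\Lambda^iN_F.\tag{3.1}$$
For $G\subset F$ we have $\mathrm{Fil}_F^i\subseteq\mathrm{Fil}_G^i$. The induced map on (3.1) is the trace on the first factor and the inclusion on the second. We filter $Z_s^{k,b}$ by
$$\Phi^j=\bigoplus_{F\notin\mathcal U}\mathcal P_{s-a}\Lambda^a(F)\wedge[F]\otimes\mathrm{Fil}_F^{c(F)-j},\qquad \Phi^{-1}=0,\quad\Phi^n=Z_s^{k,b}.\tag{3.2}$$
The horizontal part of $d$ preserves $\Phi^j$, and the vertical part maps it into $\Phi^{j+1}$. The operator $S$ also preserves the filtration, because $N_F\wedge[F]=0$ and so only tangential contractions occur in $S$.

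**Definition 3.1.** The space of *balanced double forms* is
$$\Delta_s^{k,b}=\{\omega\in Z_s^{k,b}\mid\omega\in\Phi^0,\ d\omega\in\Phi^0\}.$$

The current $[F]$ is the surface measure of $F$ times a unit element $\nu_F\in\Lambda^{c(F)}N_F$. Hence the elements of $\Phi^0$ are the sums $\sum_F\omega_F\delta_F$, where $\omega_F$ is a polynomial double form on $F$ and
$$(\alpha\otimes\beta)\delta_F=\alpha\wedge[F]\otimes\beta\wedge\nu_F.$$
The next lemma is the polynomial case of the balancing criterion in [20], together with its algebraic consequences.

**Lemma 3.2.** *The form $\sum_F\omega_F\delta_F$ is balanced if and only if*
$$\sum_{F=(G,y)}\operatorname{tr}_G\omega_F\otimes\nu_F=0\qquad\text{for all }G\notin\mathcal U,\tag{3.3}$$
*where the trace acts on both factors of $\omega_F$. Moreover,*
$$d\Delta_s^{k,b}\subseteq\Delta_s^{k+1,b},\qquad S\Delta_{s-1}^{k,b+1}\subseteq\Delta_s^{k+1,b},\qquad S^*\Delta_s^{k+1,b}\subseteq\Delta_{s-1}^{k,b+1}.$$

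*Proof.* By (2.1) and (3.1), the sum in (3.3) is, up to sign, the component on $G$ of $d\omega$ in $\Phi^1/\Phi^0$. The first inclusion follows from $d^2=0$.

Both factors of $\omega_F\delta_F$ contain $\nu_F$. In an orthonormal basis adapted to $F$ we therefore find $S(\omega_F\delta_F)=(S_F\omega_F)\delta_F$, where $S_F$ is the operator $S$ of the tangent space of $F$. The same holds for $S^*$. The operators $S_F$ and $S_F^*$ move an argument from one factor to the other and antisymmetrize, so they commute with traces. Hence they preserve (3.3). ∎

We can now apply the BGG reduction to the rows $\Delta_s^{\bullet,\ell}$ and $\Delta_{s-1}^{\bullet,\ell+1}$.

**Definition 3.3.** Let $X^k$ consist of the $\mathbb B^k$-valued elements of $\Delta_s^{k,\ell}$ if $k\le\ell$, and of $\Delta_{s-1}^{k,\ell+1}$ if $k>\ell$.

By Lemma 3.2, $(X,D)$ is a subcomplex of the distributional BGG complex.

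**Example 3.4.** For $\ell=0$, the space $X^0$ is the Lagrange space of degree $s$. The space $X^1$ consists of the Regge elements of degree $s-2$ and the balanced face terms of the introduction. For $\ell=1$, the space $X^0$ is the Nédélec space of the second kind. For $\ell=n-1$, the functions in $X^{n-1}$ correspond to the normal-normal continuous symmetric matrix fields of Hellan, Herrmann and Johnson. △

## 4. Homology theory

We show that passing from $Z$ to $\Delta$ does not change the cohomology. This rests on a local statement.

Let $F^\perp\subset W$ consist of the affine functions that vanish on $F$. Differentiation identifies $F^\perp$ with $N_F$. Define the subcomplex
$$\mathcal I_i(\sigma)=\bigoplus_{\sigma\subseteq F\notin\mathcal U}[F]\otimes\Lambda^iF^\perp\ \subseteq\ C(\sigma)\otimes\Lambda^iW.$$
Let $\mathcal R_j(\sigma)$ be spanned by the monomials $\lambda^\gamma$ of degree $j$ with $\sigma\cup\operatorname{supp}\gamma\in\mathcal T\setminus\mathcal V$. Monomials for which this union is not a simplex count as zero. The Koszul complex $\mathcal K_i(\sigma)$ has the spaces $\Lambda^{i-j}W\otimes\mathcal R_j(\sigma)$, $0\le j\le i$, and the differential
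$$\vartheta(\alpha\otimes f)=\sum_y\iota_y\alpha\otimes\lambda_yf,$$
where $y$ runs over the vertices. For $\sigma\subseteq\sigma'$, *restriction* discards the summands that do not occur for $\sigma'$.

**Lemma 4.1.** *For $\sigma\ne\emptyset$, the complexes $\mathcal I_i(\sigma)$ and $\mathcal K_i(\sigma)$ have isomorphic cohomology, compatibly with restriction. It vanishes outside degree $i$.*

*Proof.* Let $\mathbb R[F]_j$ be the space of homogeneous polynomials of degree $j$ in the $\lambda_v$ with $v\in F$. Consider the double complex
$$\bigoplus_{\sigma\subseteq F\notin\mathcal U}[F]\otimes\Lambda^{i-j}W\otimes\mathbb R[F]_j,$$
graded by $c(F)$ and $j$. One differential is $\vartheta$. The other is $d$, combined with the trace of polynomials.

For fixed $F$ we have $W\simeq F^\perp\oplus\mathbb R[F]_1$. By exactness of the Koszul complex of a polynomial ring, the $\vartheta$-cohomology is $\Lambda^iF^\perp$, located at $j=0$. So the total complex has the cohomology of $\mathcal I_i(\sigma)$.

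For fixed $j$, the complex splits over the monomials $\lambda^\gamma$ into copies of $C(\sigma\cup\operatorname{supp}\gamma)$. By (P), its cohomology is $\Lambda^{i-j}W\otimes\mathcal R_j(\sigma)$, located in codimension zero. So the total complex also has the cohomology of $\mathcal K_i(\sigma)$.

Finally, $\mathcal I_i(\sigma)$ vanishes below degree $i$, and $\mathcal K_i(\sigma)$ vanishes above degree $i$. ∎

**Theorem 4.2.** *For $s\ge n$ and every $b$, there is a local retraction of $Z_s^{\bullet,b}$ onto $\Delta_s^{\bullet,b}$. For $s\ge n+1$, there is a local retraction $\mathsf R$ of the twisted complex $Z_s^{\bullet,\ell}\oplus Z_{s-1}^{\bullet,\ell+1}$ onto $\Delta_s^{\bullet,\ell}\oplus\Delta_{s-1}^{\bullet,\ell+1}$.*

*Proof.* Let $\mathrm{gr}^j=\Phi^j/\Phi^{j-1}$. The vertical part of $d$ induces $\bar d:\mathrm{gr}^j\to\mathrm{gr}^{j+1}$. By (3.1), $(\mathrm{gr},\bar d)$ is the direct sum over $a$ and $i$ of the complexes
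$$\bigoplus_{F\notin\mathcal U}\mathcal P_{s-a}\Lambda^a(F)\otimes\mathrm{Alt}^{b-i}(F)\otimes[F]\otimes\Lambda^iN_F,\tag{4.1}$$
where the summand of $F$ lies in $\mathrm{gr}^{c(F)-i}$. For $a=n$, only $n$-simplices occur, and (4.1) lies in $\mathrm{gr}^0$.

Let $a<n$, so that $s-a\ge1$. Order the vertices of $\mathcal T$. The space $\mathcal P_{s-a}\Lambda^a(F)\otimes\mathrm{Alt}^{b-i}(F)$ has the basis
$$\lambda^\gamma\,d\lambda_I\otimes d\lambda_{I'},\qquad|\gamma|=s-a,\quad|I|=a,\quad|I'|=b-i,$$
where $\operatorname{supp}\gamma\subseteq F$ and $I,I'\subseteq F\setminus\{\min\operatorname{supp}\gamma\}$. Put $\sigma=\operatorname{supp}\gamma\cup I\cup I'$. The trace of such a form on $G$ is the corresponding basis form of $G$ if $\sigma\subseteq G$, and is zero otherwise. Hence (4.1) is, up to the sign of the differential, a direct sum of complexes $\mathcal I_i(\sigma)$ with $\sigma\neq\emptyset$.

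By Lemma 4.1, these complexes are exact in codimensions greater than $i$. The pseudoinverses of their differentials give a map $\bar H:\mathrm{gr}^j\to\mathrm{gr}^{j-1}$ with
$$\bar d\bar H+\bar H\bar d=\mathrm{Id}\quad\text{on }\mathrm{gr}^j,\qquad j\ge1.$$
It is local by Lemma 2.3. Splitting the filtrations $\mathrm{Fil}_F$ orthogonally, we lift $\bar H$ to a local map $H$ with $H\Phi^j\subseteq\Phi^{j-1}$. Then $\mathrm{Id}-dH-Hd$ preserves each $\Phi^j$ and induces zero on $\mathrm{gr}^j$ for $j\ge1$. Lemma 2.1 gives the first claim.

Since $S$ preserves the filtration, $d_S$ induces the same map $\bar d$. The same $H$ therefore proves the second claim. ∎

The proof also gives local bases. For $a<n$, the balanced forms are spanned by products of the above basis forms with cocycles of degree $i$ in $\mathcal I_i(\sigma)$. Each product is supported in the star of $\sigma$.

**Theorem 4.3.** *For $0\le\ell<n$ and $s\ge n+1$,*
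$$\mathcal H^k(X)\simeq\mathcal H_{n-k}(\mathcal T,\mathcal U)\otimes\mathbb V,\qquad0\le k\le n.$$

*Proof.* By (2.2) and Theorem 4.2, $X$ is homotopy equivalent to the twisted complex $Z_s^{\bullet,\ell}\oplus Z_{s-1}^{\bullet,\ell+1}$. Since $\kappa$ maps the second summand into the first, $\Psi$ identifies this complex with the untwisted direct sum. By Lemma 2.2, the latter retracts onto $C\otimes\mathbb V$. ∎

**Remark 4.4.** Theorem 4.2 discretizes the whole BGG diagram. For $s\ge n+q$, the map $S^q$ links $\Delta_{s-q}^{\bullet,\ell+q}$ to $\Delta_s^{\bullet,\ell}$. It induces zero on cohomology, since $S^q=\pm dS^{q-1}\kappa-S^{q-1}\kappa d$ on $Z$. The construction of [3] thus also yields distributional versions of the iterated complexes in [17], such as the grad curl complex. Their cohomology is the direct sum of that of the two rows.

## 5. Commuting projections and the Hodge Laplace problem

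In this section $s\ge n+1$ and $\Gamma_T=\emptyset$, so currents are distributions on $\Omega$. The space $X^k$ then contains all $\mathbb B^k$-valued polynomials of degree
$$t_k=s-k\quad(k\le\ell),\qquad t_k=s-k-1\quad(k>\ell).$$
Thus $s=n+1$ is the least value for which every space contains the constants.

We use one analytical result [3]. With maximal domains in $L^2$, the operators $D$ have closed range, and the harmonic space $\mathfrak H^k$ has dimension $b_k(\Omega)\dim\mathbb V$. We write $D^*$ for the Hilbert space adjoint.

**Lemma 5.1.** *The following local maps exist.*

(a) *A cochain projection $\pi_0$ from all currents onto $C$. On $Z_s$ it satisfies $\mathrm{Id}-\pi_0=dK+Kd$, where $K$ is local and preserves $Z_s$ and $Z_{s-1}$.*

(b) *A cochain map $E_0$ from $Z_s$ into the smooth forms on $\overline\Omega$. It satisfies $\mathrm{Id}-E_0=dK'+K'd$, where $K'$ is local with values in currents.*

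(c) *A linear projection $\Pi$ from all currents onto $Z_s$, and likewise onto $Z_{s-1}$.*

*Proof.* Choose a smooth partition of unity $\psi_v$ on $\overline\Omega$ with $\operatorname{supp}\psi_v\subset\{\lambda_v>0\}$ and $|\nabla^j\psi_v|\lesssim h_v^{-j}$. One is obtained from cutoff functions for the sets $\{\lambda_v\ge1/(n+1)\}$ by dividing by their sum. Let $\varphi_\sigma$ be the Whitney forms built from the $\psi_v$ in place of the $\lambda_v$ [24, Chapter IV]. Then $\varphi_\sigma$ is supported in the open star of $\sigma$, the map $\sigma\mapsto\varphi_\sigma$ carries the simplicial coboundary to $d$, and $\int_\tau\varphi_\sigma=\delta_{\sigma\tau}$ if $\dim\tau=\dim\sigma$.

(a) For $F\notin\mathcal U$, the support of $\varphi_F$ is compact in $\Omega$. Hence
$$\pi_0\omega=\sum_{F\notin\mathcal U}\Big(\int\varphi_F\wedge\omega\Big)[F]$$
is a local cochain projection onto $C$. If $K_0$ is the homotopy of Lemma 2.2, take $K=(\mathrm{Id}-\pi_0)K_0$.

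(b) The currents $\varphi_\sigma\wedge[F]$ with $\emptyset\neq\sigma\subseteq F\notin\mathcal U$ are a basis of a complex. It contains $C$, since $[F]=\sum_{v\in F}\psi_v[F]$. Filter it by $c(F)\le j$. The vertical differential splits into the complexes $C(\sigma)$, which are exact in positive degrees. As in Theorem 4.2, Lemma 2.1 gives a retraction onto the span of the $\varphi_\sigma$. The matrices of the retraction and its homotopy are local and depend only on the combinatorics. Compose this retraction with that of Lemma 2.2.

(c) For $F\notin\mathcal U$, choose a bump function $\chi_F\ge0$ on a ball of radius comparable to $h_F$, centred at the barycentre and contained in the open star of $F$. Define the components of $\Pi\omega$ in order of decreasing dimension. At $F$, subtract from $\omega$ the components already found on simplices containing $F$. Choose the component on $F$ to have the same moments as this difference against $\chi_Fq$. Here $q$ runs over the admissible densities on $F$, extended constantly in the normal directions. This procedure is local and reproduces $Z_s$. ∎

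**Theorem 5.2.** *There is a local cochain projection $\pi$ from the distributional BGG complex onto $X$. In particular,*
$$\|\pi u\|_h\lesssim\|u\|_{L^2}.$$
*The inclusion of $X$ induces isomorphisms on cohomology. For every $f\in DX^k$ there is $v\in X^k$ with*
$$Dv=f,\qquad\|v\|_h\lesssim\|f\|_h.\tag{5.1}$$

*Proof.* For an operator $A$ on ordinary currents, put $\tilde A=\Psi^{-1}(A\otimes\mathrm{Id}_{\mathbb V})\Psi$. Let $\Pi$ act componentwise. By Lemma 5.1,
$$\pi_1=\tilde\pi_0+d_S\tilde K\Pi+\tilde K\Pi d_S$$
is a local cochain map into $Z_s^{\bullet,\ell}\oplus Z_{s-1}^{\bullet,\ell+1}$, and it is the identity there. Set $\pi=Q\mathsf R\pi_1J$. For $v\in X$ we have $\pi v=QJv=v$.

It follows that the inclusion is injective on cohomology. By (2.2) and de Rham's theorem for currents, the distributional cohomology has dimension $b_k(\Omega)\dim\mathbb V$. By Theorem 4.3 and Lefschetz duality, so has $\mathcal H^k(X)$.

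The local cochain map $E=Q\tilde E_0J$ takes $X$ into smooth fields. On $X$ we have
$$\mathrm{Id}-\pi E=DK''+K''D\tag{5.2}$$
with the local map $K''=\pi Q\tilde K'J$. If $f\in DX^k$, then $Ef$ lies in the range of $D$ in $L^2$. So $Ef=Du$ with $\|u\|_{L^2}\lesssim\|Ef\|_{L^2}\lesssim\|f\|_h$. By (5.2), $v=\pi u+K''f$ satisfies (5.1). ∎

For $f\in L^2(\Omega;\mathbb B^k)$, the Hodge Laplace problem is
$$\zeta=D^*u,\qquad D\zeta+D^*Du+p=f,\qquad p\in\mathfrak H^k,\quad u\perp\mathfrak H^k.$$
For $k=0$ it includes the biharmonic equation and linear elasticity.

To discretize it, we lift the singular parts as in discontinuous Galerkin methods. Assign to each $F$ an $n$-simplex $T(F)\supseteq F$. For $v\in X^k$ with densities $v_F$, define the piecewise polynomial $Lv$ of degree $t_k$ by
$$\int_TLv\cdot q=\sum_{T(F)=T}\int_Fv_F\cdot q\qquad\text{for all }q\in\mathcal P_{t_k}(T;\mathbb B^k).$$
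By scaling, the inner product
$$(v,w)_h=(Lv,Lw)+\sum_{c(F)\ge1}h_F^{-c(F)}(v_F,w_F)_{L^2(F)}$$
induces a norm uniformly equivalent to $\|\cdot\|_h$. Let $\mathfrak H_h^k$ be the harmonic space of $X$ for this product. We seek $(\zeta_h,u_h,p_h)\in X^{k-1}\times X^k\times\mathfrak H_h^k$ such that
$$\begin{aligned}(\zeta_h,\eta)_h-(u_h,D\eta)_h&=0,\\(D\zeta_h+p_h,v)_h+(Du_h,Dv)_h&=(f,Lv),\\(u_h,q)_h&=0\end{aligned}\tag{5.3}$$
for all $(\eta,v,q)$ in the same space.

Unmarked norms are now $L^2$ norms, and $h$ is the maximal mesh size. Let $\varepsilon(w)$ be the sum of $\|w-L\pi w\|$ and the $\|\cdot\|_h$ norm of the singular part of $\pi w$. Then
$$|(\pi w,v)_h-(w,Lv)|\lesssim\varepsilon(w)\|v\|_h.\tag{5.4}$$
For $w\in\operatorname{dom}D^*$, put
$$\varepsilon^*(w)=\sup_{v\in X}\frac{|(w,LDv)-(D^*w,Lv)|}{\|v\|_h+\|Dv\|_h}.$$

**Lemma 5.3.** *As $h\to0$, we have $\varepsilon(w)\to0$ for $w\in L^2$ and $\varepsilon^*(w)\to0$ for $w\in\operatorname{dom}D^*$. If $w\in C^t(\overline\Omega;\mathbb B^j)$ with $1\le t\le t_j+1$, then $\varepsilon(w)=O(h^t)$. If moreover $w\in\operatorname{dom}D^*$ and $D^*w\in C^t(\overline\Omega)$, then $\varepsilon^*(w)=O(h^t)$.*

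*Proof.* The maps $\pi$ and $L$ are local and reproduce polynomials. Subtracting Taylor polynomials gives the bound for $\varepsilon$, and also
$$|\langle v,w\rangle-(Lv,w)|\lesssim h^t\|w\|_{C^t}\|v\|_h,$$
where the brackets denote integration against a measure. The bound for $\varepsilon^*$ follows once we show that $\langle Dv,w\rangle=\langle v,D^*w\rangle$.

Let $\chi$ be smooth and $\xi=\chi v$. We claim that $D\xi$ is a finite measure on $\Omega$. This is clear if $D$ has order one. Otherwise
$$D\xi=d\Big(\chi S^{-1}dv+\sum_i\partial_i\chi\;S^{-1}(dx_i\wedge v)\Big).$$
The forms $S^{-1}dv$ and $S^{-1}(dx_i\wedge v)$ are balanced, which proves the claim.

By a partition of unity we may assume that $\chi$ is supported in $\Omega$ or in a Lipschitz chart. Mollify $\xi$ with a kernel that samples an interior cone of the chart. The results are smooth on $\overline\Omega$, so they satisfy the desired identity, and the mollification commutes with $D$. Since $w$ and $D^*w$ are bounded and continuous, dominated convergence gives $\langle D\xi,w\rangle=\langle\xi,D^*w\rangle$.

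Finally, $\varepsilon(w)\lesssim\|w\|$ and $\varepsilon^*(w)\lesssim\|w\|+\|D^*w\|$. Test functions are dense in $L^2$. They are also dense in $\operatorname{dom}D^*$, because $D$ has maximal domain. This proves the first assertion. ∎

Write the Hodge decomposition of the solution as $u=Du_1+D^*u_2$, and put $t_{n+1}=t_n$.

**Theorem 5.4.** *For $0\le k\le n$, problem (5.3) is uniformly well posed. For every $f\in L^2$,*
$$\|\zeta-L\zeta_h\|+\|D\zeta-LD\zeta_h\|+\|u-Lu_h\|+\|Du-LDu_h\|+\|p-Lp_h\|\longrightarrow0.$$
*For $1\le t\le t_{k+1}+1$, this error is $O(h^t)$ if $\zeta$, $D\zeta$, $u$, $Du$, $D^*Du$, $p$, $u_2$ and $D^*u_2$ lie in $C^t(\overline\Omega)$. The conditions on $u_2$ and $D^*u_2$ are not needed if $k=0$ or $b_k(\Omega)=0$.*

*Proof.* The inf-sup constant of the mixed problem of a Hilbert complex depends only on its Poincaré constants [2, Theorem 3.2]. So (5.1) gives uniform well-posedness in the graph norms.

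Since $\pi p$ is closed, we can write $\pi p=p'+D\eta$ with $p'\in\mathfrak H_h^k$ and $\|\eta\|_h\lesssim\|D\eta\|_h$. From $(D\eta,D\eta)_h=(\pi p,D\eta)_h$ and $D^*p=0$ we get
$$\|\pi p-p'\|_h\lesssim\varepsilon(p)+\varepsilon^*(p).$$
Insert $(\pi\zeta,\pi u,p')$ into (5.3), and use $D\pi=\pi D$ and (5.4). Up to a constant, the three residuals have dual norms at most
$$\begin{gathered}\varepsilon(\zeta)+\varepsilon(u)+\varepsilon^*(u),\\ \varepsilon(D\zeta)+\varepsilon(p)+\varepsilon^*(p)+\varepsilon(Du)+\varepsilon^*(Du),\\ \varepsilon(D^*u_2)+\varepsilon^*(u_2).\end{gathered}$$
For the third we used $(D\pi u_1,q)_h=0$ and $Dq=0$.

If $b_k(\Omega)=0$, the third equation is void. If $k=0$, then $\mathfrak H_h^0=\mathfrak H^0$ consists of affine fields, so $Lq=q\perp u$ and the third residual is bounded by $\varepsilon(u)$. Stability, the triangle inequality and Lemma 5.3 finish the proof. ∎

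## 6. Complexes of lowest order

We return to general $\mathcal U$ and $\mathcal V$. Put $r=\ell+1$ and $\lambda_\tau=\prod_{v\in\tau}\lambda_v$. For $\sigma\in\mathcal T$ or $\sigma=\emptyset$, define
$$Y^k(\sigma)=\bigoplus_{\substack{\dim\tau=k\\ \sigma\cup\tau\in\mathcal T\setminus\mathcal V}}\Lambda^{\ell-k}\tau^\perp\otimes\lambda_\tau\quad(k\le\ell),\qquad Y^k(\sigma)=\mathcal I_r^k(\sigma)\quad(k>\ell),$$
and let $Y=Y(\emptyset)$. The differential is $\vartheta$ for $k<\ell$ and $d$ for $k>\ell$.

For $k\le\ell$ there are $\binom{n-k}{\ell-k}$ unknowns on each $k$-simplex. Theorem 6.4 identifies them with moments of the generalized trace of [17]. For $k>\ell$, the element $[F]\otimes\alpha$ is the $\mathbb B^k$-valued Dirac measure $[F]\otimes\bar\alpha$, and carries its norm $\|\cdot\|_h$. For $k\le\ell$ we use
$$\Big\|\sum_\tau\alpha_\tau\otimes\lambda_\tau\Big\|_h^2=\sum_\tau h_\tau^{n-4k}|\bar\alpha_\tau|^2,$$
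which scales like the $L^2$ norm in type $(k,\ell)$.

It remains to connect the two halves. For an $n$-simplex $T$, let $\lambda_{v,T}\in W$ be its barycentric coordinates, with $\lambda_{v,T}=0$ for $v\notin T$. We regard elements of $W$ as linear functions on $\mathbb R^{n+1}$, where the point $x$ corresponds to $(1,x)$. For a polynomial $f$ in the $\lambda_v$, let $f_T$ result from substituting $\lambda_{v,T}$ for $\lambda_v$. Define the rational function
$$\mu_f(F)=\sum_{T\supseteq F}\frac{f_T}{n!\,|T|\prod_{v\in T\setminus F}\lambda_{v,T}}.\tag{6.1}$$
The definition gives
$$\mu_{\lambda_yf}(G)=\mu_f(G\cup y)\quad(y\notin G),\qquad\sum_yb(y)\mu_{\lambda_yf}(G)=b\,\mu_f(G)\quad(b\in W).\tag{6.2}$$

**Lemma 6.1.** *Let $f$ be a monomial, $F\notin\mathcal U$, and $F\cup\operatorname{supp}f\notin\mathcal V$. Then $\mu_f(F)$ is a constant if $\deg f=c(F)$, and is zero if $\deg f<c(F)$.*

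*Proof.* The function is homogeneous of degree $\deg f-c(F)$, so it suffices to exclude poles. Each term has at most simple poles, along the hyperplanes of the facets $G\supseteq F$. No such facet lies in $\mathcal U$.

If $G\in\mathcal V$, then $\operatorname{supp}f\not\subseteq G$, and the numerator vanishes on the hyperplane. Otherwise $G$ separates two simplices $T=G\cup y$ and $T'=G\cup y'$. Then $|T|\lambda_{y,T}=-|T'|\lambda_{y',T'}$, and the remaining factors of the two terms agree on the hyperplane. So the poles cancel. ∎

For $F=(v_0,\dots,v_m)$, let $\mathsf n_F=\det(v_0,\dots,v_m,\cdot)$, with the determinant taken in $\mathbb R^{n+1}$. This generates $\Lambda^{c(F)}F^\perp$, and $\mathsf n_{(G,y)}=\iota_y\mathsf n_G$. For $f\in\mathcal R_j(\sigma)$, put
$$Mf=\sum_{\substack{\sigma\subseteq F\notin\mathcal U\\c(F)=j}}\mu_f(F)\,[F]\otimes\mathsf n_F.$$
We take $M$ as the differential from $Y^\ell(\sigma)$ to $Y^{\ell+1}(\sigma)$. If the vertices are rational, its entries are normalized intersection numbers on the toric variety of the fan over $\mathcal T$. By (6.2) and Lemma 6.1, $M$ vanishes on $\vartheta(W\otimes\mathcal R_{r-1}(\sigma))$ for $\sigma\ne\emptyset$, and $M\vartheta=0$ on $Y^{\ell-1}(\sigma)$ for all $\sigma$.

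For a vertex $v$ and a monomial $f$ with $\sigma\cup v\cup\operatorname{supp}f\notin\mathcal V$, put
$$g(v,f)=\sum_{\substack{\sigma\cup v\subseteq F\notin\mathcal U\\c(F)=\deg f}}\mu_f(F)\,[F]\otimes\lambda_{v,F}\wedge\mathsf n_F.$$
Here $\lambda_{v,F}\in W$ agrees with $\lambda_v$ on $F$. The choice does not matter, since $F^\perp\wedge\mathsf n_F=0$.

Define $\Theta:Y(\sigma)\to C(\sigma)\otimes\mathbb V$ as the inclusion for $k>\ell$, and by
$$\Theta(\alpha\otimes\lambda_\tau)=c_k\sum_{v\in\tau}g(v,\lambda_{\tau\setminus v})\wedge\alpha$$
for $k\le\ell$. The nonzero constants are fixed by $c_\ell=1/r$ and $(k+1)c_k=(-1)^{k+1}(\ell-k)c_{k+1}$. All these maps commute with restriction.

**Lemma 6.2.** *We have $dg(v,f)=M(\lambda_vf)$. Moreover, $Y(\sigma)$ is a complex and $\Theta$ is a cochain map.*

*Proof.* We compute the coefficient of $[G]$ in $dg(v,f)$. Contracting $b\wedge\mathsf n_G=0$ gives
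$$b\wedge\iota_y\mathsf n_G=b(y)\mathsf n_G\qquad(b\in G^\perp).$$
If $v\notin G$, only $F=(G,v)$ contributes, and the coefficient is $\mu_f(G\cup v)\mathsf n_G=\mu_{\lambda_vf}(G)\mathsf n_G$.

If $v\in G$, put $a=\lambda_{v,G}$. For $F=(G,y)$, the function $\lambda_{v,F}-a$ lies in $G^\perp$ and has the value $-a(y)$ at $y$. So the coefficient is
$$\sum_{y\notin G}\mu_f(G\cup y)\big(a\wedge\iota_y\mathsf n_G-a(y)\mathsf n_G\big).$$
Now $\mu_f(G)=0$ by Lemma 6.1. Taking $b\in G^\perp$ in (6.2) shows that the vector $\sum_{y\notin G}\mu_f(G\cup y)\,(1,y)$ lies in the span of $G$. Hence the first terms sum to zero. Taking $b=a$ shows that the second terms sum to $\mu_{\lambda_vf}(G)\mathsf n_G$.

This proves the identity. It implies that $dM=0$ on $Y^\ell(\sigma)$, and that
$$d\Theta(\alpha\otimes\lambda_\tau)=(k+1)c_k\,M\lambda_\tau\wedge\alpha.$$
For $k=\ell$ this is the cochain property. For $k<\ell$ we have
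$$\Theta\vartheta(\alpha\otimes\lambda_\tau)=c_{k+1}\sum_y\Big(g(y,\lambda_\tau)+\sum_{v\in\tau}g(v,\lambda_y\lambda_{\tau\setminus v})\Big)\wedge\iota_y\alpha.$$
Here $y$ may run over all vertices, because the additional terms vanish. Since $\iota_y\alpha$ is affine in $y$, the inner sum over $v$ contributes zero, by (6.2) and Lemma 6.1. Euler's identity gives $\sum_{y\in F}\lambda_{y,F}\wedge\iota_y\alpha=(\ell-k)\alpha$ modulo the ideal generated by $F^\perp$. Therefore
$$\Theta\vartheta(\alpha\otimes\lambda_\tau)=(-1)^{k+1}(\ell-k)c_{k+1}\,M\lambda_\tau\wedge\alpha,\tag{6.3}$$
which equals $d\Theta(\alpha\otimes\lambda_\tau)$. ∎

**Lemma 6.3.** *For $\sigma\ne\emptyset$, the map $\Theta:Y(\sigma)\to C(\sigma)\otimes\mathbb V$ induces isomorphisms on cohomology.*

*Proof.* The sequence $\mathbb V\otimes\mathcal R_0(\sigma)\to Y^0(\sigma)\to\dots\to Y^\ell(\sigma)$ is a subcomplex of $\mathcal K_r(\sigma)$. Filter both by the size of the support of the monomials. The graded piece of $\mathcal K_r(\sigma)$ with support $\tau$ is $\lambda_\tau$ times the Koszul complex of $\mathbb R[\tau]$. As in Lemma 4.1, its cohomology is $\Lambda^{r-|\tau|}\tau^\perp\otimes\lambda_\tau$. So the subcomplex has the same cohomology as $\mathcal K_r(\sigma)$. With $\mathcal A(\sigma)=\mathcal H^r(\mathcal K_r(\sigma))$, Lemma 4.1 gives the exact sequence
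$$0\to\mathbb V\otimes\mathcal R_0(\sigma)\to Y^0(\sigma)\to\dots\to Y^\ell(\sigma)\to\mathcal A(\sigma)\to0.$$

We claim that $M$ maps $\mathcal A(\sigma)$ bijectively onto the cocycles in $\mathcal I_r^r(\sigma)$. By Lemma 4.1 these two spaces are isomorphic, compatibly with restriction. Hence $\mathcal A(\sigma)$ embeds into the sum of the spaces $\mathcal A(F)$ with $\sigma\subseteq F\notin\mathcal U$ and $c(F)=r$, and each $\mathcal A(F)$ is one-dimensional. The functional $f\mapsto\mu_f(F)$ is nonzero on $\mathcal A(F)$, because its value at $\lambda_{T\setminus F}$ is $1/(n!|T|)$. So $M$ is injective, and therefore bijective.

Together with Lemma 4.1, this shows that $Y(\sigma)$ is exact in positive degrees and that $\mathcal H^0(Y(\sigma))=\vartheta(\mathbb V\otimes\mathcal R_0(\sigma))$. This space vanishes if $\sigma\in\mathcal V$. Otherwise, the computation (6.3) with $\tau=\emptyset$ gives
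$$\Theta\vartheta(\alpha\otimes1)=rc_0\sum_{T\supseteq\sigma}[T]\otimes\alpha.$$
Comparison with (P) finishes the proof. ∎

**Theorem 6.4.** *Let $0\le\ell<n$.*

(i) *The map $\Theta:Y\to C\otimes\mathbb V$ has a local homotopy inverse $\Xi$, with local homotopies. In particular,*
$$\mathcal H^k(Y)\simeq\mathcal H_{n-k}(\mathcal T,\mathcal U)\otimes\mathbb V.$$

(ii) *The complex $Y$ is dual to the complex $Y'$ obtained by replacing $\ell$ with $n-1-\ell$ and exchanging $\mathcal U$ and $\mathcal V$.*

(iii) *If $\Gamma_T=\emptyset$, there is a cochain map from the smooth BGG complex on $\overline\Omega$ to $Y$ that induces isomorphisms on cohomology. For $k\le\ell$ it is given, up to sign and through the duality (ii), by the moments*
$$u\mapsto\int_\tau u\wedge\beta,\qquad\dim\tau=k,\quad\beta\in\Lambda^{n-\ell}N_\tau,$$
*where the wedge product acts on the second factor.*

(iv) *If $\Gamma_T=\emptyset$, then $Y$ satisfies the uniform Poincaré inequality (5.1).*

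*Proof.* (i) Let $\mathcal N(\sigma)$ be the mapping cone of $\Theta$. Form the augmented Čech double complex
$$\mathcal N(\emptyset)\xrightarrow{\ \delta\ }\bigoplus_{\dim\sigma=0}\mathcal N(\sigma)\xrightarrow{\ \delta\ }\bigoplus_{\dim\sigma=1}\mathcal N(\sigma)\xrightarrow{\ \delta\ }\cdots,$$
where $\delta$ is the alternating sum of restrictions, with signs such that it anticommutes with the cone differential. Let $\mathrm{Tot}$ be the total complex, and let $\mathrm{Tot}'$ be the subcomplex with $\sigma\ne\emptyset$.

A summand belonging to $[F]$ occurs for the simplices $\sigma\subseteq F$. A summand belonging to $\lambda_\tau$ occurs when $\sigma\cup\tau\in\mathcal T\setminus\mathcal V$. Each of these families of simplices $\sigma$ is invariant under adding or removing a fixed vertex of $F$ or of $\tau$, respectively. Coning from that vertex contracts $\delta$. Lemma 2.1, with $\Phi^0=0$ and the filtration by degree in $\mathcal N$, gives a local contraction $K$ of $\mathrm{Tot}$.

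By Lemmas 6.3 and 2.3, the cones $\mathcal N(\sigma)$ with $\sigma\ne\emptyset$ have uniformly bounded contractions. Lemma 2.1, with the filtration by $\dim\sigma$, gives a local contraction $K'$ of $\mathrm{Tot}'$.

The map $\mathrm{Id}-K'\delta$ on $\mathcal N(\emptyset)$ is a cochain section of the projection $\mathrm{pr}:\mathrm{Tot}\to\mathcal N(\emptyset)$. Hence $\mathrm{pr}\,K(\mathrm{Id}-K'\delta)$ is a local contraction of $\mathcal N(\emptyset)$. Its blocks provide $\Xi$ and the homotopies.

(ii) Let $\dim\tau=k\le\ell$. For $\gamma\in\Lambda^{\ell-k}\mathbb R^{n+1}$, pair $\alpha\otimes\lambda_\tau\in Y^k$ with $[\tau]\otimes\det(\tau,\gamma,\cdot)\in Y'^{\,n-k}$ to give $\alpha(\gamma)$. This pairing is perfect. Since $(\iota_y\alpha)(\gamma)=\alpha(y\wedge\gamma)$, the maps $\vartheta$ and $d$ are transposes. The other halves are paired in the same way. Finally,
$$\mu_{\lambda_\tau}(F)=\sum_{T\supseteq\tau\cup F}\frac{(\lambda_\tau\lambda_F)_T}{n!\,|T|\prod_{v\in T}\lambda_{v,T}}$$
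is symmetric in $\tau$ and $F$, so the two middle operators are transposes.

(iii) Let $\Theta'$ be the map $\Theta$ of $Y'$. To $u$ assign the functional $\eta\mapsto\pm\int\Psi Ju\wedge\Theta'\eta$ on $Y'$, using the wedge pairing into $\Lambda^{n+1}W\simeq\mathbb R$. By Stokes' theorem this is a cochain map, for suitable signs depending only on $k$. It is the composition of $\Psi J$, the de Rham map, and the transpose of $\Theta'$. Each of these induces isomorphisms on cohomology.

For $k\le\ell$, take $\eta=[\tau]\otimes\beta$, put the origin on $\tau$, and write $Ju=(u,w)$. Then $w\wedge\beta=0$ for reasons of degree. Since $\iota_x\beta=0$ on $\tau$, also $\kappa w\wedge\beta=0$ there. Only $\int_\tau u\wedge\beta$ remains.

(iv) Put $\pi_Y=\Xi\pi_0\Psi J$ and $E_Y=Q\Psi^{-1}E_0\Theta$. By (2.2), Lemma 5.1 and (i), there are local homotopies
$$\pi_YE_Y\sim\Xi\pi_0E_0\Theta\sim\Xi\pi_0\Theta=\Xi\Theta\sim\mathrm{Id}.$$
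This is (5.2) for $Y$, and (5.1) follows as before. ∎

**Example 6.5.** Let $\Gamma_T=\emptyset$. Applying $Q\Psi^{-1}$ to the identity $d\Theta=\Theta M$ gives
$$\overline{M\lambda_\tau}=D\Big(\frac1{\ell+1}\sum_{v\in\tau}\lambda_v\,\overline{M\lambda_{\tau\setminus v}}\Big),\qquad\dim\tau=\ell.$$
Thus $M$ is the distributional operator $D$, applied to a measure on the simplices of codimension $\ell$. This removes the obstacle described in the introduction.

For $\ell=0$, the operator $M$ is the Hessian of piecewise affine functions. For $\ell=1$, the measure is
$$\tfrac12(\lambda_v\nabla^2\lambda_y+\lambda_y\nabla^2\lambda_v)=\tfrac12\nabla^2(\lambda_v\lambda_y)-\operatorname{sym}(d\lambda_v\otimes d\lambda_y).$$
Since $D$ annihilates Hessians, $M$ is, up to sign, the distributional linearized curvature of the Regge basis functions. So $Y$ is the Regge complex in dimension $n$. For $n=3$ and $\ell=2$, the operator $M$ is a div div operator from faces to vertices. △

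## 7. Conclusions

The balancing condition extends the theory of discrete distributional differential forms to all BGG complexes of double forms. Condition (P), which governs the de Rham case in [19], again suffices for the cohomology. The dimension enters the polynomial degree only linearly.

Some questions remain. Theorem 6.4 concerns the trace moments and Dirac measures of [17]. It does not cover the additional bubble degrees of freedom, the higher order spaces, or the iterated lowest order complexes proposed there, and our spaces of arbitrary order are different from theirs. The convergence theory is proved for $X$ with natural boundary conditions, and its constants may depend on $s$.

Finally, $\delta$-forms can be multiplied, and the product obeys the Leibniz rule [20]. The spaces $\Delta_s^{k,b}$ may therefore be useful for nonlinear equations of Monge–Ampère type.
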